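\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{question}[lem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{CP}}
\newcommand{\M}{\operatorname{Mod}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Push}{\mathcal{P}}

\begin{document}

\title[Lefschetz fibrations without sections]
{Lefschetz fibrations without sections \\ in every genus greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $g\geq2$ there are infinitely many simply connected genus--$g$ Lefschetz fibrations over the $2$--sphere with no section. Baykur and Hamada found the first fibrations without sections, in genera $7$ and $9$. We also prove that the possible divisibilities of the fiber class in genus $g$ are exactly the divisors of $g-1$, so that $2$--sections need not exist once $g\geq4$. For every $g\geq4$ we obtain fibrations with pseudosections but no multisections with spherical components. In genus $2$ our examples have homotopy sections, and the obstruction comes from the geometry of the curve graph.
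\end{abstract}

\maketitle

\setcounter{secnumdepth}{2}
\tableofcontents

\section{Introduction}

Whether a Lefschetz fibration over the $2$--sphere must have a section was for a long time a basic open question; it is Problem~2.22 of \cite{K3}. Baykur and Hamada \cite{BH} recently found the first counterexamples: infinite families of genus $7$ and of genus $9$. These have pseudosections, and those of genus $9$ have no multisection with a spherical component. In genus $1$ a section always exists, by the classification of elliptic Lefschetz fibrations \cite[Chapter~8]{GS}. Our main theorem settles the question in all remaining genera.

\begin{mainthm}\label{thm:a}
For every $g\geq2$, there are infinitely many pairwise non-isomorphic genus--$g$ symplectic Lefschetz fibrations over $S^2$ that have simply connected total spaces and no sections, not even continuous ones. Those of genus $2$ have pseudosections and homotopy sections. For every $g\geq4$, there are also infinitely many genus--$g$ Lefschetz fibrations that have pseudosections but no multisections with spherical components.
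\end{mainthm}

We use the terminology of \cite{BH}. Let $f\colon X\to S^2$ have regular fiber $F$. A \emph{pseudosection} is an embedded surface whose intersection number with $F$ is one. A \emph{homotopy section} is a map $S^2\to X$ of degree one over the base. A \emph{$d$--section}, or \emph{multisection}, is an embedded surface that misses the critical points and is a degree--$d$ simple cover of the base with positive branch points.

The obstruction introduced in \cite{BH} is a central element $\omega(f)$ of the group $G(f)=\pi_1(X\setminus F)$, represented by a meridian of $F$. There it is evaluated on two explicit factorizations by computer. Our second result determines which obstructions occur, as soon as the genus is about twice the number of generators.

\begin{mainthm}\label{thm:b}
Let $G$ be a finitely presented group generated by $k\geq1$ elements, let $\omega\in G$ be central, and let $g\geq\max\{2k,k+2\}$. There is a genus--$g$ Lefschetz fibration $f$ with $(G(f),\omega(f))\cong(G,\omega)$ if and only if $\omega^{g-1}\in[G,G]$. In that case there are such fibrations with arbitrarily many critical points.
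\end{mainthm}

For $\omega=1$ this realizes $G$ as $\pi_1(X)$, as first done by Amor\'os, Bogomolov, Katzarkov and Pantev \cite{ABKP}, now in a genus that does not depend on the relators; compare \cite{Korkmaz09,Kobayashi}.

Let $m(f)$ be the divisibility of the fiber class modulo torsion. Gompf \cite{Gompf} constructed achiral fibrations with $m(f)>1$. For Lefschetz fibrations, the equality $m(f)=1$ was asserted in \cite{Stipsicz}; a gap in the proof was noted in \cite{Baykur}, and the assertion is recorded as open in \cite{BH}, where it is also asked whether $2$--sections always exist. Both questions have negative answers.

\begin{mainthm}\label{thm:c}
Let $g\geq2$ and $m\geq1$. There is a genus--$g$ Lefschetz fibration with $m(f)=m$ if and only if $m$ divides $g-1$, and then there are infinitely many with simply connected total space. Consequently, all genus--$g$ Lefschetz fibrations have $2$--sections if and only if $g\leq3$.
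\end{mainthm}

For Theorem~\ref{thm:b} we fix an epimorphism $\phi\colon\pi_1(\Sigma_g)\to G$ and use only Dehn twists about curves in its kernel. One positive relation, of the kind found by Matsumoto, Cadavid and Korkmaz \cite{Matsumoto,Cadavid,Korkmaz01}, lets us write the inverses of many such twists as positive words. This use of a positive relation is familiar from \cite{ABKP,Korkmaz09}. Modulo these twists, a point push over $\omega$ turns out to be the $(g-1)$--st power of a handle push, and handle pushes commute. Theorem~\ref{thm:c} and the cases $g\geq3$ of Theorem~\ref{thm:a} follow. As an independent check that fiber classes can be divisible, Subsection~\ref{subsec:genus3} gives a holomorphic genus--$3$ example on a rational surface.

Genus $2$ needs a different obstruction, and in our examples $G(f)$ is trivial. We write the hyperelliptic involution as a product $U$ of eight twists, all commuting with a second involution, and multiply $U$ by its conjugate under a high power of a pseudo-Anosov map. Hyperbolicity of the curve graph shows that a section would force a lift of $U$, or of a conjugate rearrangement of its factors, to have finite order. A finite branched cover shows that this cannot happen. The shortening argument in this proof adapts the minimal cut systems used by Ol'shanskii \cite{Olshanskii} for hyperbolic groups.

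\smallskip
\noindent\textit{Conventions.}
Lefschetz fibrations have base $S^2$ and connected fibers. They are relatively minimal, have at least one critical point, and have distinct critical values. In genus at least $2$ they are symplectic \cite[Theorem~10.2.18]{GS}. We write $\Sigma$ for the closed fiber, $p$ for a marked point, and $\pi=\pi_1(\Sigma,p)$. A \emph{curve} is an essential simple closed curve in $\Sigma$, which misses $p$ whenever we work in $\M(\Sigma,p)$. The right-handed twist about $c$ is $t_c$, and mapping classes act from right to left. The push of $p$ along $\gamma\in\pi$ is $\Push_\gamma$. For simple $\gamma$ it equals $t_{\gamma_L}^{-1}t_{\gamma_R}$, where $\gamma_L,\gamma_R$ are the left and right push-offs. Standard facts about mapping class groups can be found in \cite{FM}.

\section{Obstructions to sections}\label{sec:prelim}

This section collects the tools. We recall the obstruction of \cite{BH}, bound the divisibility of the fiber class, and prove two lemmas on isometries of curve graphs. The genus is at least $2$ throughout.

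\subsection{Monodromy lifts}\label{subsec:lifts}

Let $f$ have monodromy factorization $t_{c_1}\cdots t_{c_r}=1$ in $\M(\Sigma)$. Then $G(f)=\pi/\langle\!\langle c_1,\dots,c_r\rangle\!\rangle$. If the $c_i$ miss $p$, the same product in $\M(\Sigma,p)$ equals some $\Push_\gamma$, and $\omega(f)$ is the class of $\gamma$ in $G(f)$. The following are proved in \cite[Section~2]{BH}.
\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} The element $\omega(f)$ is central, and $\pi_1(X)=G(f)/\langle\omega(f)\rangle$.
\item\label{O2} The order of $\omega(f)$ in the abelianization of $G(f)$ is $m(f)$. A pseudosection exists if and only if $m(f)=1$. For $d\geq2$, a $d$--section exists if and only if $m(f)$ divides $d$.
\item\label{O3} There is a map $S^2\to X$ of degree $d$ over the base if and only if $\omega(f)^d=1$.
\end{enumerate}

By a \emph{twist lift} of $t_c$ we mean an element
\[
t_{c'}^{\,j}\,t_{c''}^{\,1-j}\in\M(\Sigma,p),\qquad j\in\Z,
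\]
where $c',c''$ are disjoint curves that miss $p$ and are isotopic to $c$ in $\Sigma$. A continuous section of $f$ gives twist lifts of $t_{c_1},\dots,t_{c_r}$ whose product is $1$; compare \cite[Theorem~3.19]{HP}. Indeed, the section marks a point in each regular fiber. If it misses a given critical point, the local marked monodromy is a Dehn twist. If it passes through that point, the local marked monodromy is supported in an annulus containing $p$, and so has the displayed form.

\subsection{The divisibility of the fiber class}

\begin{lem}\label{lem:divides}
For a Lefschetz fibration of genus $g$, the integer $m(f)$ divides $g-1$. Equivalently, $\omega(f)^{g-1}\in[G(f),G(f)]$.
\end{lem}

\begin{proof}
Write $[F]=m\alpha$ modulo torsion, with $m=m(f)$. Then $\alpha^2=0$. An almost complex structure compatible with $f$ has $c_1(F)=2-2g$. Since $c_1$ is characteristic, $c_1(\alpha)$ is even. Thus $2m$ divides $2-2g$. The second formulation follows from \ref{O2}.
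\end{proof}

\subsection{Curve graphs}\label{subsec:graphs}

Let $\CC$ and $\CC_p$ be the curve graphs of $\Sigma$ and $(\Sigma,p)$. Forgetting $p$ gives an equivariant $1$--Lipschitz map $\Pi\colon\CC_p\to\CC$. We use two theorems.
\begin{itemize}
\item (Masur--Minsky \cite{MM}.) Both graphs are $\delta$--hyperbolic for some $\delta$, and pseudo-Anosov classes have positive stable translation length.
\item (Bowditch \cite[Theorem~1.3 and Lemma~2.2]{Bowditch}.) Both actions are acylindrical: for each $\rho$ there are $L,M$ such that at most $M$ mapping classes move each of two given vertices at distance at least $L$ by at most $\rho$. Moreover, there is $\eta>0$ such that every mapping class has bounded orbits or has stable translation length at least $\eta$.
\end{itemize}
For elementary hyperbolic geometry we refer to \cite[Chapters~III.H and III.$\Gamma$]{BrH}.

\begin{lem}\label{lem:orbit}
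For each $R$ there is $C$ with the following property, in either graph. If a mapping class $h$ of infinite order moves vertices $y$ and $y'$ by at most $R$, then $y'$ lies within $C$ of the orbit $\langle h\rangle y$.
\end{lem}

\begin{proof}
If $h$ has unbounded orbits, then $\eta|i-j|\leq d(h^iy,h^jy)\leq R|i-j|$, and likewise for $y'$. The two orbits are quasi-geodesics with constants depending only on $R$, and they lie at finite Hausdorff distance. Stability of quasi-geodesics bounds that distance in terms of $R$.

Otherwise some vertex $x$ has an orbit of diameter at most $\rho_0$, where $\rho_0$ depends only on $\delta$. Thinness of quadrilaterals gives $\rho\geq\rho_0$, depending only on $\delta$, with this property. If two geodesics of length at least $L+S+\rho$ start within $\rho_0$ and end within $S$ of each other, then their points at distance $L$ from the start are within $\rho$. Take $L,M$ from acylindricity for this $\rho$. If $d(x,y)\geq L+MR+\rho$, then the $M+1$ elements $1,h,\dots,h^M$ move both $x$ and the vertex of $[x,y]$ at distance $L$ from $x$ by at most $\rho$, which is impossible. So $y$, and similarly $y'$, is within $L+MR+\rho$ of $x$.
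\end{proof}

\begin{lem}\label{lem:merge}
For each $r\geq2$ and $R$ there is $R'$ with the following property. Suppose that $h_1\cdots h_r=1$ in $\M(\Sigma,p)$ and that each $h_i$ moves some vertex of $\CC_p$ by at most $R$. Then, after Hurwitz moves, two consecutive entries move a common vertex by at most $R'$.
\end{lem}

\begin{proof}
The case $r=2$ is trivial, so let $r\geq3$. Choose an integer $\lambda$ such that, in a geodesic polygon with at most $5r$ sides, every vertex on one side is within $\lambda$ of a vertex on another side. We may assume that $R$ is an integer with $R\geq2\lambda$. Put $s=R+\lambda+1$.

Let $P$ be the sphere with $r$ punctures. Its fundamental group acts on $\CC_p$, with the standard generators acting as the $h_i$. A \emph{cut system} consists of two things:
\begin{itemize}
\item a graph embedded in $P$, made of a trivalent tree with $r$ leaves and a loop at each leaf, where each loop bounds a once-punctured disk whose interior misses the graph;
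\item an equivariant map to $\CC_p$ from the preimage of this graph in the universal cover of $P$, sending vertices to vertices and edges to geodesics, possibly of length zero.
\end{itemize}
We require each loop to have length at most $R$. Cut systems exist by hypothesis. Choose one that minimizes the total length of the tree. Besides the punctured disks, the graph has one complementary disk. Its boundary lifts to a geodesic polygon in $\CC_p$ with $5r-6$ sides, two for each tree edge and one for each loop.

We claim that each edge $e$ ending at a leaf $v$ has length less than $2s$. Suppose not. On one of the two sides coming from $e$, let $y$ be the vertex at distance $s$ from the end $v$. It is within $\lambda$ of a vertex $y'$ on another side. This side is not the loop at $v$, because $s>R+\lambda$. We modify the cut system by drawing a chord across the complementary disk, and mapping it to a geodesic.

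\emph{Case 1: the side containing $y'$ does not come from $e$.} If it is a loop, replace $y'$ by one of its ends. Now $d(y,y')<s$. Add the chord from $y$ to $y'$, and delete the part of $e$ between $y$ and the end other than $v$. The deleted part has length at least $s$.

\emph{Case 2: $y'$ lies on the second side coming from $e$, at distance $s'$ from the end $v$.} If $|s-s'|>\lambda$, replace the segment of $e$ between these two positions by the chord from $y$ to $y'$. If $|s-s'|\leq\lambda$, then $y$ is within $2\lambda\leq R$ of the vertex at position $s$ on the second side. The chord between these two vertices is a loop around the puncture at $v$. Use it as the new loop, and delete the old loop and the first $s$ units of $e$.

In each case we get a strictly shorter embedded tree joining the loops. Erasing bivalent vertices and splitting other vertices by edges of length zero makes it a cut system without lengthening it. This contradiction proves the claim.

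Some vertex of the tree is adjacent to two leaves. Based at this vertex, the paths in the tree to the loops give a standard generating system of $\pi_1(P)$ in which these two leaves are consecutive. The two corresponding mapping classes move the image of the base vertex by at most $4s+R$. Any two standard generating systems differ by Hurwitz moves and a simultaneous conjugation, and the latter does not affect the conclusion.
\end{proof}

\section{Constructions of examples}\label{sec:examples}

We first write down the genus--$2$ fibrations, whose analysis is postponed to Section~\ref{sec:calculations}. We then develop the construction for higher genera and prove Theorems~\ref{thm:b} and~\ref{thm:c}.

\subsection{The genus--$2$ fibrations}\label{subsec:genus2}

Let $\Sigma$ be the Riemann surface $y^2=x^6-1$, with the involutions
\[
\iota(x,y)=(x,-y),\qquad\theta(x,y)=(-x,y).
\]
They generate a group $K\cong(\Z/2)^2$, with quotient map $q=x^2\colon\Sigma\to S^2$. The branch points of $q$ are $0$, $\infty$ and the cube roots of unity $\xi_1,\xi_2,\xi_3$. The local monodromies are $\theta$ at $0$, $\theta\iota$ at $\infty$, and $\iota$ at each $\xi_j$.

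Every orientation-preserving homeomorphism of $S^2$ fixing these five points lifts to $\Sigma$, and its lifts commute with $K$. Let $E$ be the group of all such lifts, modulo lifts of isotopies fixing the five points. By the Birman--Hilden theorem \cite{BiH}, $E$ is a subgroup of $\M(\Sigma)$. The quotient $E/K$ is the pure mapping class group of the five-pointed sphere, which is torsion-free. So all torsion of $E$ lies in $K$.

Let $\alpha$ be an embedded arc from $0$ or $\infty$ to another branch point, missing the other three, and let $\nu(\alpha)$ be a disk neighborhood of it. Then $c_\alpha=q^{-1}(\alpha)$ is a $K$--invariant curve, and $q^{-1}(\nu(\alpha))$ is an annulus around it. The twist $t_{c_\alpha}$ lifts the twist about $\partial\nu(\alpha)$, so it belongs to $E$. If $\alpha$ ends at some $\xi_j$, then $c_\alpha$ is nonseparating and passes through the two Weierstrass points over $\xi_j$. If $\alpha$ joins $0$ to $\infty$, then $c_\alpha$ is separating.

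Take four arcs from $0$ to the other branch points, disjoint except at $0$. The twist about $\partial\nu(\alpha)$ pushes $0$ around the other end of $\alpha$. In a suitable order, the product of these four pushes is trivial. Let $M_0$ be the product of the four twists $t_{c_\alpha}$ in that order; it lies in $K$. Define $M_\infty$ in the same way with arcs from $\infty$.

Recall that the abelianization $\ell\colon\M(\Sigma)\to\Z/10$ sends nonseparating twists to $1$ and separating twists to $2$. The involution $\theta$ reverses each curve of $M_0$. Hence $M_0$ acts trivially on the $\theta$--invariant plane in $H_1(\Sigma;\mathbb Q)$, on which $\iota$ and $\theta\iota$ act by $-1$. Since $\ell(M_0)=5$, we get $M_0=\theta$. (This is one half of Matsumoto's relation \cite{Matsumoto}.) Symmetrically, $M_\infty=\theta\iota$. We have obtained a positive factorization
\[
U:=M_0M_\infty=\iota
\]
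with six nonseparating and two separating twists, all in $E$.

Put $\zeta=e^{\pi i/3}$. For $j\in\Z/6$, let $d_j\subset\Sigma$ be the preimage of the short arc of the unit circle in the $x$--plane from $\zeta^j$ to $\zeta^{j+1}$. The multicurves $d_0\cup d_2\cup d_4$ and $d_1\cup d_3\cup d_5$ cut $\Sigma$ into four hexagons. So by Thurston's construction \cite[Section~14.1]{FM},
\[
\psi=t_{d_0}t_{d_2}t_{d_4}\,(t_{d_1}t_{d_3}t_{d_5})^{-1}
\]
is pseudo-Anosov. As $\theta(d_j)=d_{j+3}$, we have $\theta\psi\theta^{-1}=\psi^{-1}$. Since $\iota$ is central in $\M(\Sigma)$,
\begin{equation}\label{eq:Wn}
U\cdot\psi^nU\psi^{-n}=1
\end{equation}
is a positive factorization with $16$ twists. Let $f_n\colon X_n\to S^2$ be the corresponding genus--$2$ Lefschetz fibration.

\subsection{Higher genera examples}\label{subsec:higher}

Now let $\Sigma$ have genus $g\geq3$. Fix an epimorphism $\phi\colon\pi\to G$ and a central element $\omega\in G$. A curve is \emph{admissible} if its conjugacy class lies in $\ker\phi$. Twists about admissible curves belong to
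\[
\Gamma_\phi=\{h\in\M(\Sigma,p):\phi\circ h_*=\phi\}.
\]
Let $\T$ be the set of $h$ such that both $h$ and $h^{-1}$ are products of positive twists about admissible curves. It is a normal subgroup of $\Gamma_\phi$, and we put $Q=\Gamma_\phi/\T$. An admissible curve $c$ is \emph{good} if $t_c\in\T$. A \emph{good handle} is a one-holed torus in $\Sigma\setminus\{p\}$ whose fundamental group is killed by $\phi$ and which contains a good nonseparating curve. A curve is \emph{mobile} if it is admissible, nonseparating, and disjoint from some good handle. These notions are invariant under $\Gamma_\phi$.

\begin{lem}\label{lem:good}
\begin{enumerate}[label=(\roman*)]
\item If a product of positive twists about admissible curves lies in $\T$, then all of these curves are good.
\item An admissible curve that meets a good curve transversely once is good.
\item The boundary of a good handle, and all nonseparating curves in it, are good.
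\item Mobile curves are good.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), write the product as $ut_cv$. Then $t_c^{-1}=v(ut_cv)^{-1}u$. For (ii), if admissible curves $c,d$ meet once, then $t_ct_d\in\Gamma_\phi$ carries $c$ to $d$. Part (iii) follows from (ii) and the relation $t_{\partial T}=(t_at_b)^6$, where $a,b$ are curves in the handle $T$ that meet once.

For (iv), let $c$ be mobile and disjoint from the good handle $T$. A neighborhood of the union of $c$, $T$ and a connecting arc is a two-holed torus killed by $\phi$, with boundary curves $c$ and $c'$. Cut it along $b$. The lantern relation gives
\[
t_ct_{c'}t_b^2=t_{\partial T}\,t_xt_y,
\]
where $x$ and $y$ each meet $a$ once. The right side lies in $\T$ by (ii) and (iii). Now apply (i).
\end{proof}

Let $c$ be an admissible nonseparating curve. Cut $\Sigma$ along $c$ and cap off with disks $D_+,D_-$, the \emph{feet} of $c$, to get a closed surface $\Sigma_c$. A \emph{motion} of the feet is an isotopy of $\Sigma_c$ that fixes $p$, starts at the identity, and ends at a map that is the identity on both feet. Its final map defines an element of $\M(\Sigma,p)$. Its \emph{traces} are the loops $r_+,r_-$ described by the centers of the feet. We have
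\[
\pi/\langle\!\langle c\rangle\!\rangle=\pi_1(\Sigma_c,p)*\langle\tau\rangle,
\]
where $\tau$ crosses $c$ once. So $\phi$ is defined on $\pi_1(\Sigma_c,p)$, and $\phi(r_\pm)$ is defined up to conjugacy. If we base the traces using the two halves of $\tau$, a motion acts trivially on the first factor and by
\begin{equation}\label{eq:slide}
\tau\longmapsto r_+\,\tau\,r_-^{-1}.
\end{equation}
In particular, by moving one foot we can multiply a simple loop that crosses $c$ once by any element of $\pi_1(\Sigma_c)$, modulo $\langle\!\langle c\rangle\!\rangle$. The loop remains simple and still crosses $c$ once.

\begin{lem}\label{lem:feet}
Let $c$ be mobile.
\begin{enumerate}[label=(\roman*)]
\item A motion of its feet with $\phi(r_+)=\phi(r_-)=1$ lies in $\T$.
\item All motions with $\phi(r_+)=\phi(r_-)=\omega$ lie in $\Gamma_\phi$ and have the same image in $Q$.
\end{enumerate}
\end{lem}

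\begin{proof}
(i) Rotating a foot gives a power of $t_c$, which lies in $\T$. By the exact sequence of the two-strand pure braid group of $\Sigma_c\setminus\{p\}$, the given motion is, up to such rotations, a motion of $D_+$ alone followed by a motion of $D_-$ alone. Both have trace in $\ker\phi$. By symmetry it suffices to treat $D_+$.

Let $S=\Sigma_c\setminus(D_-\cup\{p\})$, with base point $*$ at the center of $D_+$. Let $\Lambda\subset\pi_1(S,*)$ be the subgroup of loops along which the motion of $D_+$ lies in $\T$. Let $T\subset S$ be a good handle missing $D_+$, and let $a,b\subset T$ be curves that meet once.

Suppose that $r$ is a simple loop at $*$, that $\phi(r)=1$, and that $r$ crosses $a$ or $b$ exactly once. The motion along $r$ is $t_{r_L}^{-1}t_{r_R}$ times a power of $t_c$. Both push-offs are good by Lemma~\ref{lem:good}(ii). Hence $r\in\Lambda$.

Every path from $*$ to $\partial T$ outside $T$ is homotopic, relative to its ends, to an embedded arc: push the end $*$ of a fixed arc along a suitable loop. Joining $a$ or $b$ to $*$ by such an arc gives a loop of the kind just considered. These loops generate the normal closure $N_T$ of $\pi_1(T)$ in $\pi_1(S,*)$, so $N_T\subset\Lambda$. Finally, by moving one foot of $b$ as in \eqref{eq:slide}, we can represent any element of $\pi_1(S,*)/N_T$ by a simple loop that crosses $b$ once. If the element is killed by $\phi$, that loop lies in $\Lambda$. So $\Lambda$ contains every loop killed by $\phi$.

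(ii) Such a motion preserves $\phi$ by \eqref{eq:slide}, because $\omega$ is central. The quotient of two of them satisfies the hypothesis of (i).
\end{proof}

When motions as in Lemma~\ref{lem:feet}(ii) exist, we denote their common class by $\beta(c)\in Q$. Conjugating a motion gives
\begin{equation}\label{eq:betainv}
\beta(h(c))=\beta(c)\qquad\text{for }h\in\T.
\end{equation}
Bounding pairs supply such motions. Suppose that coherently oriented curves $z'$ and $z''$ are the left and right boundaries of a two-holed torus $V\subset\Sigma\setminus\{p\}$, and that $\phi(z')=\omega$. Suppose also that $V$ contains a mobile curve $c$ that does not separate $V$. Surgery on $c$ turns $V$ into an annulus containing both feet. Hence $\phi(z'')=\omega$, and rotating the interior of this annulus once shows that
\begin{equation}\label{eq:bp}
[\,t_{z'}^{-1}t_{z''}\,]=\beta(c)\quad\text{in }Q.
\end{equation}

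The next lemma will provide the first good curve. The fibration in its proof is a double branched cover of a ruled surface, like those of \cite{Matsumoto,Cadavid,Korkmaz01}. We use the theorem of Grigorchuk and Kurchanov \cite{GK} that any two epimorphisms from the fundamental group of a closed orientable surface onto a free group $\mathbb F_k$ agree up to automorphisms of the two groups.

\begin{lem}\label{lem:seed}
Let $k\geq1$ and $g\geq2k$. There are an epimorphism $\phi_0\colon\pi\to\mathbb F_k$, standard generators $a_1,b_1,\dots,a_g,b_g$ of $\pi$, and a positive factorization of the identity in $\M(\Sigma,p)$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\phi_0(a_1),\dots,\phi_0(a_k)$ is a basis, and $\phi_0$ kills all the other generators;
\item all curves of the factorization lie in $\ker\phi_0$, and one of them is $b_g$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y$ be a Riemann surface of genus $k$ with a degree--$2$ map $x\colon Y\to\PP^1$, and let $w\neq w'$ be two ramification points. Put $j=g-2k+1\geq1$. Let $B_0\subset\PP^1_x\times\PP^1_t$ be a general curve of bidegree $(j,2)$, and let $B\subset Y\times\PP^1_t$ be its preimage. Then $B$ is smooth, its projection to $\PP^1_t$ has only simple ramification points, and $\mathcal O(B)$ is the square of $\mathcal O(jw)\boxtimes\mathcal O(1)$. Let $Z$ be the associated double cover of $Y\times\PP^1_t$.

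The map $Z\to\PP^1_t$ has only nondegenerate critical points. Its regular fibers are double covers of $Y$ with $2j$ branch points, so they have genus $g$. Every component of every fiber dominates $Y$, so the vanishing cycles are essential. They die in $\pi_1(Y)$. Some line $\{y\}\times\PP^1_t$ is tangent to $B$, and its preimage splits into two sections. Either section gives a positive factorization of the identity in $\M(\Sigma,p)$. A fiber with two nodes contributes two commuting twists.

Choose $t_0$ with $(w',t_0)\in B$. The fiber over $t_0$ has a single node. Its normalization is a double cover of $Y$ with $2j-2$ branch points, associated with $\mathcal O(jw-w')$. This cover is connected: it is ramified if $j>1$, and the line bundle is nontrivial if $j=1$. So the corresponding vanishing cycle $c$ is nonseparating, and the image $I$ of $\pi_1(\Sigma_c)$ in $\pi_1(Y)$ has index at most $2$.

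Map $\pi_1(Y)$ onto $\mathbb F_k$ by killing the meridians of a handlebody bounded by $Y$. If $I$ has index $2$, choose the handlebody so that some meridian is not in $I$. Then $I$ maps onto $\mathbb F_k$. Let $\phi_0$ be the composite $\pi\to\pi_1(Y)\to\mathbb F_k$. By \eqref{eq:slide}, there is a curve $d$ in $\ker\phi_0$ that meets $c$ once. Collapsing a neighborhood of $c\cup d$ gives an epimorphism from the fundamental group of a genus--$(g-1)$ surface onto $\mathbb F_k$. By \cite{GK} and the Dehn--Nielsen--Baer theorem, it has the form in (i) for suitable standard generators. Complete these with $a_g=d$ and $b_g=c$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:b} and~\ref{thm:c}}

\begin{proof}[Proof of Theorem~\ref{thm:b}]
The condition is necessary by Lemma~\ref{lem:divides}. Conversely, assume that $\omega^{g-1}\in[G,G]$. Let $\phi$ be the map $\phi_0$ of Lemma~\ref{lem:seed} followed by an epimorphism $\mathbb F_k\to G$. Let $T_1,\dots,T_g\subset\Sigma\setminus\{p\}$ be disjoint one-holed tori, with $T_i$ containing the curves $a_i$ and $b_i$.

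The curve $b_g$ is good by Lemma~\ref{lem:good}(i), so $T_g$ is a good handle. Hence $b_1,\dots,b_{g-1}$ are mobile, and therefore good. Since $g-1>k$, the torus $T_{g-1}$ is a good handle too, and so $b_g$ is mobile. Write $a=a_{g-1}$ and $b=b_{g-1}$.

\smallskip
\noindent\emph{Step 1: a point push is a product of $g-1$ classes $\beta$.}
The map $\phi$ is already onto on the complement of $T_{g-1}\cup T_g$. So there is a motion $\mu$ of one foot of $b_g$, supported away from $T_{g-1}$, such that the simple based loop $z=\mu(a_g)$ satisfies $\phi(z)=\omega$. For $i\leq g-1$ put $T_i'=\mu(T_i)$ and $b_i'=\mu(b_i)$. Note that $T'_{g-1}=T_{g-1}$ and $b'_{g-1}=b$. The curves $b_i'$ are admissible. For $i\leq g-2$ they miss $T_{g-1}$, so all of them are mobile.

The complement of a neighborhood of $z$ and of the tori $T_i'$ is an annulus with $g-1$ holes. Every coherently oriented curve in it that separates $z_L$ from $z_R$ has image $\omega$ under $\phi$. Choose disjoint such curves $z_0=z_R,z_1,\dots,z_{g-1}=z_L$, with only the $i$--th hole between $z_{i-1}$ and $z_i$. Then
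\[
\Push_z^{-1}=t_{z_R}^{-1}t_{z_L}=\prod_{i=1}^{g-1}t_{z_{i-1}}^{-1}t_{z_i}.
\]
By \eqref{eq:bp}, the class of $\Push_z^{-1}$ in $Q$ is $\beta(b_1')\cdots\beta(b'_{g-1})$.

\smallskip
\noindent\emph{Step 2: these classes are all equal.}
Fix $i\leq g-2$. In the holed annulus choose curves $z',z''$ as above with only the holes $i$ and $g-1$ between them. They bound a genus--$2$ subsurface $V$ containing $T_i'$ and $T_{g-1}$. Let $b^*\subset V$ be a band sum of $b_i'$ and $b$ along an arc that misses $a$. Then $b^*$ is admissible, misses $b$, and meets $a$ once, so it is good. The element $t_at_{b^*}t_bt_a\in\T$ carries $b$ to $b^*$. Thus $b^*$ is mobile, and $\beta(b^*)=\beta(b)$ by \eqref{eq:betainv}.

Neither $b_i'\cup b$ nor $b^*\cup b$ separates $V$. For each of these pairs, we can split $V$ into two two-holed tori, the one adjacent to $z'$ containing the first curve and the other containing $b$. Applying \eqref{eq:bp} to both splittings gives
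\[
\beta(b_i')\beta(b)=[\,t_{z'}^{-1}t_{z''}\,]=\beta(b^*)\beta(b).
\]
Hence $\beta(b_i')=\beta(b)$, and $[\Push_z^{-1}]=\beta(b)^{g-1}$.

\smallskip
\noindent\emph{Step 3: $\beta(b)^{g-1}=1$.}
Let $T$ be $T_{g-1}$ or $T_g$, and fix an arc from $p$ to $T$. Replace $T$ by a disk, push this disk along a loop $r$ that misses $p$, and put $T$ back. This \emph{handle push} lies in $\Gamma_\phi$, because $\phi$ kills $T$. It is a motion of the feet of the mobile curve $b_{g-1}$, respectively $b_g$, with both traces equal to $r$. By Lemma~\ref{lem:feet}(i), its class in $Q$ depends only on $\phi(r)$. We obtain an antihomomorphism $\kappa_T\colon G\to Q$, and $\kappa_{T_{g-1}}(\omega)=\beta(b)$.

Join $T_{g-1}$ and $T_g$ by a band to form a genus--$2$ subsurface killed by $\phi$. Its nonseparating curves are all good, by repeated use of Lemma~\ref{lem:good}(ii), and their twists generate its mapping class group. So an element of $\T$ carries $T_{g-1}$ to $T_g$. Therefore $\kappa_{T_{g-1}}$ and $\kappa_{T_g}$ have the same image.

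Let $h$ be a push of $T_g$ supported away from $T_{g-1}$. It conjugates the push of $T_{g-1}$ along $r$ to the push along $h(r)$. Once $T_g$ is replaced by a disk, $h$ is isotopic to the identity relative to $T_{g-1}\cup\{p\}$. Hence $r$ and $h(r)$, based by the fixed arc, have the same image in $G$. So the images of $\kappa_{T_{g-1}}$ and $\kappa_{T_g}$ commute. As these images coincide, they are abelian. It follows that $\kappa_{T_{g-1}}$ kills $[G,G]$, and
\[
\beta(b)^{g-1}=\kappa_{T_{g-1}}(\omega^{g-1})=1.
\]

\smallskip
\noindent\emph{Step 4: the factorization.}
We have shown that $\Push_z\in\T$. Thus $\Push_z$ is a product of positive twists about admissible curves.

Choose finitely many relators for $G$ in the generators $\phi(a_1),\dots,\phi(a_k)$. The quotient of $\pi$ by the good curves $b_1,\dots,b_g,a_{k+1},\dots,a_g$ is $\mathbb F_k$. By \eqref{eq:slide}, each relator is represented in $\mathbb F_k$ by a curve that meets $b_g$ once. Such a curve is admissible, hence good. So $\ker\phi$ is normally generated by finitely many good curves. Each good curve occurs in a positive factorization of the identity by admissible curves. Append these factorizations to the positive word for $\Push_z$.

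The result is a positive word equal to $\Push_z$, whose curves normally generate $\ker\phi$. Forgetting $p$ gives a Lefschetz fibration with $G(f)\cong G$ and $\omega(f)=\phi(z)=\omega$. Appending more copies of the factorization in Lemma~\ref{lem:seed} increases the number of critical points and does not change this pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:c}]
Necessity is Lemma~\ref{lem:divides}. For $g=2$ we have $m=1$, and untwisted fiber sums of the standard fibration on $\PP^2\#13\overline{\PP}{}^2$ are examples. For $g\geq3$, apply Theorem~\ref{thm:b} with $k=1$, $G=\Z/m$ and $\omega$ a generator. The total spaces are simply connected by \ref{O1}, and $m(f)=m$ by \ref{O2}. Their Euler characteristics are unbounded. The last assertion follows from \ref{O2}, since $g-1$ divides $2$ exactly when $g\leq3$.
\end{proof}

\subsection{A separate genus--$3$ fibration}\label{subsec:genus3}

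The following example is not used elsewhere. The surface is a bidouble cover in the sense of Catanese \cite{Catanese}.

\begin{prop}\label{prop:holomorphic}
There is a holomorphic genus--$3$ fibration $X\to\PP^1$ on a rational surface $X\cong\PP^2\#13\overline{\PP}{}^2$, with irreducible fibers and only nondegenerate critical points, whose fiber class is divisible by $2$.
\end{prop}

\begin{proof}
Let $q_0,q_1,q_2$ be general forms of bidegree $(2,1)$ on $\PP^1_x\times\PP^1_t$, with zero curves $B_0,B_1,B_2$. Put
\[
X=\{(y,x,t)\in\PP^2\times\PP^1_x\times\PP^1_t:\ [y_0^2:y_1^2:y_2^2]=[q_0:q_1:q_2]\}.
\]
This is a smooth $(\Z/2)^2$--cover of $\PP^1_x\times\PP^1_t$, branched along the $B_i$. A general fiber of $t$ covers $\PP^1_x$ with six branch points, so it has genus $3$.

Critical points of $t$ arise in two ways. Each $B_i$ is simply tangent to two lines $t=\mathrm{const}$, and each tangency gives two nondegenerate critical points. Each of the twelve points of $\bigcup_{i<j}B_i\cap B_j$ gives one critical point. Near it $t-t_0=\lambda_iy_i^2+\lambda_jy_j^2+\cdots$ with $\lambda_i\lambda_j\neq0$, so it is nondegenerate too. Every line $t=\mathrm{const}$ crosses at least two of the $B_i$ transversely at points lying on no other, so all fibers are irreducible.

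There are $24$ critical points, so $X$ has Euler characteristic $16$. A general fiber of $x$ is a conic. Hence $X$ is a rational ruled surface blown up twelve times. Finally, let $L,H,F$ be the pullbacks of the hyperplane classes of the three factors. The defining equation gives $2L=2H+F$ in $H^2(X;\Z)$.
\end{proof}

This fibration has no pseudosection. Six of its fibers have two nodes. A small smooth perturbation separates the critical values without changing $X$ or the fiber class.

\section{Calculations}\label{sec:calculations}

We return to the genus--$2$ fibrations $f_n$ and the notation of Subsection~\ref{subsec:genus2}.

\subsection{Fundamental group of the genus--$2$ examples}

\begin{prop}\label{prop:pi1}
If $n\equiv1\pmod3$, then $G(f_n)=1$.
\end{prop}

\begin{proof}
The group $\pi$ has index $4$ in the orbifold fundamental group $\Delta$ of $\Sigma/K$. The arcs defining $M_0$ give involutions $s_0,s_1,s_2,s_3,s_\infty$ that generate $\Delta$ and whose product, in a suitable order, is $1$. The curves of $M_0$ represent the elements $(s_0s_j)^2$ for $j=1,2,3,\infty$.

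Let $N$ be the normal closure in $\pi$ of the curves of $U$. These curves are $K$--invariant, so $N$ is normal in $\Delta$. In $\Delta/N$ the element $s_0$ is central. The curves of $M_\infty$ likewise make $s_\infty$ central. So $s_1,s_2,s_3$ have a central product of order at most $2$, and therefore commute. Thus $\pi/N$ is an elementary abelian $2$--group, and $G(f_n)$ is the quotient of $H_1(\Sigma;\Z/2)$ by the vanishing cycles.

Label the Weierstrass point over $x=\zeta^j$ by $j$, and identify $H_1(\Sigma;\Z/2)$ with the even subsets of $\Z/6$ modulo complements. The nonseparating curves of $U$ represent $\{0,3\}$, $\{1,4\}$ and $\{2,5\}$. The map $\psi$ permutes the labels by $(0\,4\,2)(1\,3\,5)$. So $\psi^n$ sends these three classes to $\{4,5\}$, $\{2,3\}$ and $\{0,1\}$. The six pairs are the edges of a connected graph on $\Z/6$, so they span.
\end{proof}

\subsection{Lifts of finite order}

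\begin{lem}\label{lem:infinite}
Choose a nonempty subset of the eight factors of $U$, and replace each by an $E$--conjugate. Let $h\in\M(\Sigma,p)$ be a product of twist lifts of these, one for each, in any order. If the image $\bar h\in\M(\Sigma)$ is $1$ or $\iota$, then $h$ has infinite order.
\end{lem}

\begin{proof}
We have $\ell(\iota)=\ell(U)=6+4=0$ in $\Z/10$, while a proper nonempty subset of the factors has total weight strictly between $0$ and $10$. So all eight factors are used. The action on the two points of $q^{-1}(0)$ is a homomorphism $E\to\Z/2$. It has the same value on $\bar h$ as on $U=\iota$, and $\iota$ exchanges these points. Hence $\bar h=\iota$.

Let $\widetilde E\subset\M(\Sigma,p)$ be the preimage of $E$. We identify it with the group of lifts of elements of $E$ to the universal cover $\mathbb H^2$ of $\Sigma$, modulo lifted isotopies. Let $Z\to S^2$ be the $(\Z/2)^2$--cover branched over $\xi_1,\xi_2,\xi_3$. The surface $Z$ is a sphere with six ramification points, and $\mathbb H^2\to S^2$ factors through $Z$. Each element of $\widetilde E$ descends to $Z$ and permutes these six points. This defines a homomorphism
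\[
\chi\colon\widetilde E\to S_6.
\]

Every $E$--conjugate of a factor of $U$ is some $t_{c_\alpha}$. Let $c'$ be a curve that misses $p$ and is isotopic to $c_\alpha$ in $\Sigma$. Then $t_{c'}\in\widetilde E$ corresponds to a lift of $t_{c_\alpha}$ that is the identity on some component of the preimage of $S^2\setminus\nu(\alpha)$ in $\mathbb H^2$. The disk $\nu(\alpha)$ contains at most one $\xi_j$. So its preimage in $Z$ is a union of disks, each containing at most one ramification point, and the complement of these disks is connected. The induced map of $Z$ is a deck transformation on this complement and fixes an open set, so it is the identity there. It therefore fixes all six points. Thus $\chi$ kills all twist lifts in the product, and $\chi(h)=1$.

The preimage of $\langle\iota\rangle$ in $\widetilde E$ is the Fuchsian group of the orbifold $\Sigma/\langle\iota\rangle$. If $h$ had finite order, it would be a half turn about a point over some $\xi_j$. It would then induce a nontrivial deck transformation of $Z$, and this moves four of the six points. That contradicts $\chi(h)=1$.
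\end{proof}

\subsection{The genus--$2$ examples in the curve graph}

All constants in this subsection are independent of $n$. Recall that $\iota$ acts trivially on $\CC$.

Let $y$ be a vertex of $\CC$. The involution $\theta$ sends a geodesic from $y$ to $\theta y$ to another geodesic with the same ends. So it moves a middle vertex of this geodesic by at most a constant $\epsilon$. Put
\[
A=\{y\in\CC:d(y,\theta y)\leq\epsilon\}.
\]
This set is $E$--invariant and contains the curves of $U$. It satisfies $d(y,A)\leq d(y,\theta y)$ for all $y$. Points of a geodesic between two vertices of $A$ are moved a bounded amount by $\theta$, so $A$ is quasiconvex.

\begin{lem}\label{lem:anchor}
For each $R$ there is $C$ such that, if $e\in E\setminus\langle\iota\rangle$ moves a vertex $y$ by at most $R$, then $d(y,A)\leq C$.
\end{lem}

\begin{proof}
If $e$ has finite order, it is $\theta$ or $\theta\iota$, and $d(y,A)\leq R$. Suppose that $e$ has infinite order. It commutes with $\theta$, so it moves both ends of a geodesic $[y,\theta y]$ by at most $R$. It therefore moves a middle vertex $y_0\in A$ by an amount bounded in terms of $R$. By Lemma~\ref{lem:orbit}, $y$ is boundedly close to $\langle e\rangle y_0\subset A$.
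\end{proof}

Put
\[
A'=\psi^nA,\qquad E'=\psi^nE\psi^{-n},\qquad\Gamma=\langle E,E'\rangle,\qquad D_n=d(A,A').
\]
The involution $\theta'=\psi^n\theta\psi^{-n}$ moves the vertices of $A'$ by at most $\epsilon$. So $\theta'\theta=\psi^{2n}$ moves a vertex of $A$ nearest to $A'$ by at most $2D_n+2\epsilon$. Since $\psi$ has positive stable translation length, $D_n\to\infty$.

We call the sets $\gamma A$ and $\gamma A'$, for $\gamma\in\Gamma$, the \emph{regions} of the first and second kind.

\begin{lem}\label{lem:regions}
For all large $n$, no region is of both kinds, and distinct regions are at distance at least $D_n$. The stabilizers of $A$ and $A'$ in $\Gamma$ are $E$ and $E'$.
\end{lem}

\begin{proof}
Write $D=D_n$. We first prove that, for $e\in E\setminus\langle\iota\rangle$,
\begin{equation}\label{eq:pingpong}
d(y,A')\leq d(y,A)\quad\Longrightarrow\quad d(ey,A')>d(ey,A)=d(y,A).
\end{equation}
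Take a geodesic $[a,a']$ of length $D$ from $A$ to $A'$, and let $z$ be its vertex at distance $\lfloor D/4\rfloor$ from $a$. Then $d(z,A)=\lfloor D/4\rfloor$ and $d(z,A')\geq3D/4$.

Suppose that $d(y,A')\leq d(y,A)$, and let $u\in A$ and $u'\in A'$ be nearest to $y$. In the pentagon with corners $a,a',u',y,u$, the point $z$ is within $3\delta$ of a side other than $[a,a']$. For large $D$, quasiconvexity excludes $[u,a]$ and $[a',u']$. The side $[u',y]$ is also excluded, since it would give
\[
d(y,A')\geq d(y,z)+3D/4-6\delta>d(y,z)+D/4\geq d(y,A).
\]
So $z$ is within $3\delta$ of a point $z_1\in[y,u]$. The distance $d(z_1,u)=d(z_1,A)$ is within $3\delta$ of $\lfloor D/4\rfloor$.

If also $d(ey,A')\leq d(ey,A)$, the same argument applies to $ey$ and the geodesic $e[y,u]$. It puts $z$ within $3\delta$ of $ez_2$, where $z_2\in[y,u]$ and $d(z_1,z_2)\leq6\delta$. Then $d(z,ez)\leq12\delta$. For large $D$ this contradicts Lemma~\ref{lem:anchor}. This proves \eqref{eq:pingpong}. The same statement holds with $(A,E)$ and $(A',E')$ exchanged.

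Any $\gamma\in\Gamma\setminus E$ can be written as $e_r\cdots e_1e_0$, where $r\geq1$, $e_0\in E$, and $e_1,e_2,\dots$ lie alternately in $E'\setminus\langle\iota\rangle$ and $E\setminus\langle\iota\rangle$. Let $y\in A$. By \eqref{eq:pingpong} and induction, for $i\geq1$ the point $e_i\cdots e_1e_0y$ is at distance at least $D$ from both $A$ and $A'$. (The induction also records that it is closer to $A'$ for odd $i$ and to $A$ for even $i$.) So $\gamma A$ is at distance at least $D$ from $A\cup A'$. The symmetric statement holds for $\gamma A'$ with $\gamma\notin E'$. Together with $d(A,A')=D$, these prove the lemma.
\end{proof}

\begin{prop}\label{prop:nosection}
For all large $n$, the fibration $f_n$ has no continuous section.
\end{prop}

\begin{proof}
A section gives twist lifts $u_1,\dots,u_{16}$ of the factors of \eqref{eq:Wn} with $u_1\cdots u_{16}=1$. Consider any tuple obtained from this one by Hurwitz moves. Its entries are twist lifts of $\Gamma$--conjugates of the sixteen factors, one for each factor. The underlying curve of an entry lies in a unique region, and we say that the entry \emph{belongs} to that region. Eight entries belong to regions of each kind.

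An \emph{$R$--block} is a nonempty string of consecutive entries with two properties:
\begin{itemize}
\item they all belong to one region $H$;
\item their product moves some vertex $y_0\in\CC_p$ with $d(\Pi y_0,H)\leq R$ by at most $R$.
\end{itemize}
A twist lift fixes a vertex over its underlying curve, so each entry alone is a $0$--block.

\smallskip
\noindent\emph{Claim.} For each $R'$ there is $C$ with the following property. If $h$ is the product of an $R'$--block with region $H$, and $h$ moves $y\in\CC_p$ by at most $R'$, then $d(\Pi y,H)\leq C$.

\smallskip
After conjugating we may assume that $H=A$. By Lemma~\ref{lem:regions}, the entries of the block are then twist lifts of $E$--conjugates of distinct factors of $U$. So the image $\bar h$ of $h$ lies in $E$. If $\bar h\notin\langle\iota\rangle$, apply Lemma~\ref{lem:anchor} to $\Pi y$. If $\bar h\in\langle\iota\rangle$, then $h$ has infinite order by Lemma~\ref{lem:infinite}. By Lemma~\ref{lem:orbit}, $y$ is boundedly close to some $h^jy_0$, and $\Pi(h^jy_0)=\Pi y_0$ is within $R'$ of $A$. This proves the claim.

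\smallskip
Suppose now that the tuple is divided into $r\geq2$ consecutive $R$--blocks. Apply Lemma~\ref{lem:merge} to their products, and take $R'\geq R$. A Hurwitz move on these products is realized by Hurwitz moves on the entries. It exchanges two blocks and conjugates one of them by an element lying over $\Gamma$, so it takes $R$--blocks to $R$--blocks. We may thus assume that the products of two adjacent blocks move a common vertex $y$ by at most $R'$.

By the claim, $\Pi y$ is within $C$ of both of their regions. If $D_n>2C$, the two regions coincide by Lemma~\ref{lem:regions}. The two blocks then form a single $R''$--block, where $R''=\max\{2R',C\}$. So the tuple is now divided into $r-1$ consecutive $R''$--blocks.

Start with sixteen $0$--blocks and repeat this step fifteen times. The fifteen constants $C$ that occur do not depend on $n$, so for large $n$ every step can be carried out. In the end all sixteen entries belong to one region. This is impossible, because they belong to regions of both kinds.
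\end{proof}

\subsection{Proof of Theorem~\ref{thm:a}}

\subsubsection*{Genus $2$}
Take $f_n$ with $n$ large and $n\equiv1\pmod3$. It has no continuous section by Proposition~\ref{prop:nosection}. By Proposition~\ref{prop:pi1} and \ref{O1}--\ref{O3}, the manifold $X_n$ is simply connected, and $f_n$ has a pseudosection and a homotopy section.

To distinguish these fibrations, consider the diameter in $\CC$ of the set of vanishing cycles, minimized over all monodromy factorizations of the fibration. This is a finite isomorphism invariant. Every factorization Hurwitz equivalent to \eqref{eq:Wn} has curves in regions of both kinds, so for $f_n$ the invariant is at least $D_n$. Since $D_n\to\infty$, infinitely many of the $f_n$ are pairwise non-isomorphic.

\subsubsection*{Genus $g\geq3$}
Theorem~\ref{thm:c} gives infinitely many fibrations with simply connected total space and $m(f)=g-1\geq2$. A continuous section would have intersection number one with the fiber, so none exists.

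\subsubsection*{Multisections in genus $g\geq4$}
Apply Theorem~\ref{thm:b} with $k=2$, where $G$ is the integral Heisenberg group and $\omega$ is the commutator of its two generators. This element is central, has infinite order, and lies in $[G,G]$. The resulting fibrations have unbounded Euler characteristic, and they have pseudosections by \ref{O2}. By \ref{O3}, every sphere in the total space has degree zero over the base. Each component of a multisection has positive degree, so none is a sphere. \qed

\subsection{Epilogue: low genus}

Theorem~\ref{thm:a} determines the genera in which sections can fail to exist, but it leaves open which obstructions occur in the two lowest of them. Our genus--$2$ examples have $\omega(f)=1$, and we have not made the bound on $n$ explicit. Our genus--$3$ examples have no pseudosections.

\begin{question}
Does every genus--$2$ Lefschetz fibration have a homotopy section? Is there a genus--$3$ Lefschetz fibration with a pseudosection but no section?
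\end{question}

\end{document}
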